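\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{majthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exa}[prop]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\renewcommand{\Im}{\operatorname{Im}}

\title[Invariant tori without twist]{Without twist, invariant tori still fill every energy level up to an exponentially small set}
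\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arnold, Kozlov and Neishtadt conjectured that in a generic analytic nearly integrable system with two degrees of freedom, the points lying on no invariant torus form a set of exponentially small measure. We prove this for every integrable Hamiltonian without critical points whose level curves contain no straight segment, and for generic perturbations depending on actions and angles. Isoenergetic degeneracy of any finite order is allowed. The bound holds on each energy level separately, so it also applies to nontwist area-preserving maps.
\end{abstract}

\maketitle

\section{Introduction}

Consider a real analytic Hamiltonian
\[
H(I,\ph)=h(I)+\e f(I,\ph),\qquad I\in\R^2,\quad \ph\in\T^2=(\R/2\pi\Z)^2 .
\]
Classical KAM theory produces invariant tori that are graphs over $\T^2$. They leave gaps around the resonances, of total measure $O(\sqrt\e)$ when $h$ is non-degenerate. The gaps contain other tori, which form island chains. Near a point where $h$ is \emph{isoenergetically degenerate}, that is, where
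\[
\nabla h^\perp\,\Hess h\,(\nabla h^\perp)^\top=0,
\]
the gaps are wider. There they also contain the meandering tori constructed by Kaloshin, Koval and Pan \cite{KKP}. We ask how much of the phase space remains once tori of all shapes are counted.

By a \emph{KAM torus} we mean an analytically embedded invariant Lagrangian torus on which the flow is analytically conjugate to a Diophantine linear flow. For a compact set $D\subset\R^2$, the \emph{non-torus set} $\cN_\e$ consists of the points of $D\times\T^2$ that lie on no KAM torus.\footnote{The union of all KAM tori is $\sigma$-compact. Indeed, parametrizations with given analytic, bi-Lipschitz and Diophantine bounds, and with image in a given compact set, form a compact family. So $\cN_\e$ is a Borel set.} In 1985 Arnold, Kozlov and Neishtadt made the following conjecture \cite[Remark 6.17]{AKN}.
\begin{quote}
``It is natural to expect that in a generic (analytic) system with two degrees of freedom and with frequencies that do not vanish simultaneously the total measure of the `non-torus' set corresponding to all the resonances is exponentially small.''
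\end{quote}
Biasco and Chierchia \cite{BC4} proved it for natural systems $\frac12|I|^2+\e f(\ph)$. We prove it in general.

\begin{Main}\label{A}
Let $h$ be real analytic near $D$. Assume that $\nabla h\ne0$ on $D$ and that $h$ is constant on no straight segment meeting $D$. Then for a generic\footnote{Both in the sense of an open dense set and in the sense of probability one; see Proposition~\ref{genf}.} analytic $f$ there is $a>0$ such that, for all small $\e>0$,
\[
\meas\cN_\e\le\exp(-\e^{-a}).
\]
\end{Main}

The assumption on segments holds for an open dense set of $h$. It permits isoenergetic degeneracy of any finite order. Theorem~\ref{A} does not come from discarding the energies at which the twist fails or separatrices reconnect: no energy is exceptional.

\begin{Main}\label{B}
In the setting of Theorem~\ref{A}, for all small $\e>0$ and \emph{every} $E$, the Liouville measure of $\cN_\e\cap\{H=E\}$ in the level $\{H=E\}$ is at most $\exp(-\e^{-a})$.
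\end{Main}

In particular, the meandering channels of \cite{KKP} are filled with tori up to an exponentially small set. The points with a positive Lyapunov exponent also have exponentially small measure on each level. Applying the result to a single level gives a statement about maps.

\begin{Main}\label{C}
Let $h(y)$ be real analytic near a compact interval $Y$, and not affine. For a generic analytic $f(x,y,t)$, $2\pi$-periodic in $x$ and $t$, there is $a>0$ with the following property. For small $\e>0$, all points of $\T\times Y$ outside a set of area $\exp(-\e^{-a})$ lie on analytic circles that are periodic under the time-$2\pi$ map of $h+\e f$.
\end{Main}

The exponent $a$ that we obtain is small, and we make no claim that it is optimal. Our method uses the genericity of $f$, and we do not decide whether it can be dropped.

\subsection{Why the twist cannot be small on a large set}
Near a resonance, $H$ is exponentially close to a system with one degree of freedom. At a degenerate resonance a typical model is
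\[
K(x,y)=y^3/3-y+\lambda\cos x .
\]
For $\lambda>2/3$ it has a channel of meandering curves bounded by two separatrices. The construction of \cite{KKP} rests on the behaviour of the period $T$ in this channel. It tends to infinity at both ends, so it has a minimum. There the twist vanishes again, and the next meander can be built.

For us these twistless curves are the obstacle. The KAM theorem applies only where the twist is much larger than the remainder, and the twistless curves cannot be avoided. We turn the idea around and use the growth of $T$ at the separatrices to show that $T$ is nowhere too flat.
\begin{itemize}
\item Suppose $T$ is nearly constant on a tiny interval of energies. Then it stays nearly constant under analytic continuation, up to complex energies far from the nearby critical values.
\item At such energies the continued period is bounded. So the original period was bounded. This rules out flatness near any separatrix, however degenerate.
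\item If $T$ is bounded and nearly constant, the time-$T$ map is nearly the identity on a small ball. By analyticity it is then nearly the identity everywhere. This is false far from the resonance.
\end{itemize}
No asymptotic expansion of $T$ is used. This lets us treat all singularities of the model, and all their bifurcations, at once.

\section{Precise formulation of the results}

Fix $r,s>0$. Let $h$ be bounded and holomorphic on the complex $r$-neighborhood $V_rD$ of $D$, and real at real points. Put $\omega=\nabla h$. For $l\in\Z^2$ let $|l|=|l_1|+|l_2|$. Perturbations belong to the Banach space $\cB$ of real functions $f=\sum_l f_l(I)e^{il\cdot\ph}$, with $f_l$ holomorphic on $V_rD$ and
\[
\|f\|=\sup_l\, e^{s|l|}\sup_{V_rD}|f_l|<\infty .
\]

\begin{defi}
Let $m\ge2$. We say that $h$ is \emph{of type $m$} if, for all $I\in D$ and all unit vectors $u\in\R^2$,
\begin{align}
&\omega(I)\ne0,\tag{a}\label{ca}\\
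&\textstyle\sum_{j=1}^m|\partial_u^jh(I)|>0.\tag{b}\label{cb}
\end{align}
\end{defi}

By compactness, the hypothesis of Theorem~\ref{A} says that $h$ is of type $m$ for some $m$. Type $2$ is isoenergetic non-degeneracy. With $m=4$, failure of \eqref{cb} imposes four equations on the three parameters $(I,u)$. So \eqref{cb} holds after adding almost any small polynomial of degree $4$, and it is an open condition.

For a primitive $k\in\Z^2$ define the resonant set and the resonant potential
\[
R_k=\{I\in D:\omega(I)\cdot k=0\},\qquad f^k(I,x)=\sum_{j\neq0}f_{jk}(I)e^{ijx}.
\]

\begin{defi}
Let $\beta\ge0$. We call $f\in\cB$ \emph{$\beta$-non-degenerate} if, with $k$ running over primitive vectors,
\begin{align}
&f^k(I,\cdot)\not\equiv0\quad\text{for all $k$ and all }I\in R_k,\tag{c}\label{cc}\\
&\liminf_{|k|\to\infty}\ |k|^\beta\,\inf_{I\in D}\Big(\frac{|\omega(I)\cdot k|}{|k|}+e^{s|k|}|f_k(I)|\Big)>0.\tag{d}\label{cd}
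\end{align}
Let $\nu(f)\ge1$ be the least bound on the number of critical points, counted with multiplicity, that a function $f^k(I,\cdot)$ with $I\in R_k$ has on a single level.
\end{defi}

For large $|k|$, condition \eqref{cd} makes $f^k(I,\cdot)$ close to a multiple of a shifted cosine. The remaining $k$ give a compact family of non-constant analytic functions. Hence $\nu(f)$ is finite.

\begin{prop}\label{genf}
Let $h$ be of type $m$.
\begin{enumerate}
\item The $0$-non-degenerate $f$ with $\nu(f)\le3$ contain an open dense subset of $\cB$.
\item Let $f\in\cB$ and $\tau>0$. Let $\xi_l=\overline{\xi_{-l}}$, $l\ne0$, be uniformly distributed in $\{|\xi|\le\tau\}$ and independent for distinct pairs $\pm l$. Then $f+\sum\xi_le^{-s|l|}e^{il\cdot\ph}$ is almost surely $3m$-non-degenerate with $\nu\le3$.
\end{enumerate}
Both statements also hold in the subspace of functions independent of $I_2$.
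\end{prop}

\begin{Main}\label{D}
Let $h$ be of type $m$ and let $f$ be $\beta$-non-degenerate. There are $a>0$, depending only on $m$, $\beta$ and $\nu(f)$, and $\e_0>0$ with the following property. For $0<\e<\e_0$ and every $E$, the Liouville measure of $\cN_\e\cap\{H=E\}$ is at most $\exp(-\e^{-a})$.
\end{Main}

Together with Proposition~\ref{genf} this is Theorem~\ref{B}. Integrating over $E$ and decreasing $a$ gives Theorem~\ref{A}. For a generic pair $(h,f)$ the exponent is an absolute constant.

For Theorem~\ref{C}, enlarge $Y$ slightly and apply Theorem~\ref{D} to $I_2+h(I_1)+\e f$ on the level $0$. This integrable part has finite type because $h$ is not affine. The Liouville measure is $dx\,dy\,dt$, and a KAM torus meets $\{t=0\}$ in a cycle of analytic circles.

\section{History and some examples}

\subsection{Earlier work}
The bound $O(\sqrt\e)$ for the complement of the graph tori is classical \cite{Ne,P82}. R\"ussmann \cite{Ru} obtained power bounds under weak non-degeneracy. Medvedev, Neishtadt and Treschev \cite{MNT} showed that tori occupy most of the neighborhood of a generic simple resonance.

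The closest work is that of Biasco and Chierchia \cite{BC2,BC4}. For $\frac12|I|^2+\e f(\ph)$ with generic $f$, they prove an exponentially small bound away from $I=0$ \cite[Corollary 1.2]{BC4}. They also treat more degrees of freedom, which we do not. An extension to $h(I)+\e f(\ph)$ with convex $h$ is discussed in \cite{BBCZ}. In these papers the reduced system is a generalized pendulum with a Morse potential, and the twist is estimated from the logarithmic expansion of the action at a separatrix. If $f$ depends on $I$, critical points of the potential collide as the energy varies. If $h$ is degenerate, the kinetic term is no longer quadratic. In both cases that expansion is unavailable.

Two ideas in our proof come from Biasco and Chierchia. One is the form of condition \eqref{cd} \cite{BC4}. The other is averaging with almost no loss of analyticity in the angles \cite{BC3}. They also note that the twist vanishes between two separatrices.

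Invariant curves of nontwist maps were studied by Sim\'o \cite{Si} and by Delshams and de la Llave \cite{DL}. The paper \cite{KKP} constructs meanders of every order and does not consider the measure problem. From it we take the description of a degenerate resonance by its channels, and the role of the period function.

Our use of semialgebraic geometry to control periods is borrowed from work on zeros of Abelian integrals \cite{Va,BNY}. The polynomial charts use a device of Tougeron \cite{To}.

\subsection{Some examples}
The perturbation $f=\sum_{k\text{ primitive}}e^{-s|k|}e^{ik\cdot\ph}$ is $0$-non-degenerate with $\nu=1$, whatever $h$ is.

\begin{exa}
$h=\frac12|I|^2$ has type $2$ away from the origin. The potentials of \cite{BC4} are $2$-non-degenerate with $\nu=1$.
\end{exa}

\begin{exa}
$h=I_1^2+I_2^3$, the opening example of \cite{KKP}, has type $3$ away from the origin.
\end{exa}

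\begin{exa}
$h=I_2+I_1^3$, the standard nontwist model, has type $3$. The whole line $I_1=0$ is resonant and degenerate. As the energy varies, the reduced system can pass through singularities such as $x^3+y^3$, for an open set of $f$.
\end{exa}

\begin{exa}
$h=I_1I_2$ violates \eqref{cb} at $(1,0)$. For $H=I_1I_2+\e\cos\ph_1$ on the level $0$, every orbit with $I_2\ne0$ reaches $I_1=0$. So no torus on this level stays near $(1,0)$. See \cite{BK} for the genericity of such drift.
\end{exa}

\section{Structure of the argument}

Fix $h$ and $f$ as in Theorem~\ref{D}. Positive constants $c,C$ may depend on $h$ and $f$. We put $Q=\e^{-b}$ and write $Q^*$ for a power of $Q$ whose exponent depends only on $m$ and $\beta$. We choose $b=b(m,\beta)>0$ so small that $\e^{1/m}Q^*\to0$ for each of the finitely many such powers below. Throughout, $\e$ is small, and $o(1)$ refers to $\e\to0$.

We use three known results.

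\smallskip\noindent\textbf{(T1) Two constants} (see \cite{Ra}). Let $F$ be holomorphic on the unit disc, with $|F|\le M$. Suppose $|F|\le\eta\le M$ on a subset of $[-\frac12,\frac12]$ of measure at least $\delta$. Then $|F|\le M(\eta/M)^{c/\log(2/\delta)}$ on $\{|w|\le\frac34\}$, with $c$ absolute.

\smallskip\noindent\textbf{(T2) Sublevel sets} (see \cite{Ru}). Let $F$ be a function on an interval of length at most $1$. Suppose $\|F\|_{C^{q+1}}\le M$ and $\max_{0\le j\le q}|F^{(j)}|\ge1/M$ everywhere. Then $\meas\{|F|\le t\}\le CM^Ct^{1/q}$, with $C=C(q)$.

\smallskip\noindent\textbf{(T3) KAM} (a consequence of \cite[Theorem 1]{BC1}). There is an absolute $C_1$ with the following property. Let $B\subset\R^2$ have diameter at most $3$, and let $0<\eta<\frac12$. Let $\cH_0(J)+\cH_1(J,\theta)$ be real holomorphic on the complex $\eta$-neighborhood of $B\times\T^2$. Suppose $\|\Hess\cH_0\|\le1/\eta$ and $|\cH_1|\le\delta\le\eta^{C_1}$ there, and $|\det\Hess\cH_0|\ge\eta$ on $B$. Then KAM tori cover $B\times\T^2$ up to outer measure $\eta^{-C_1}\sqrt\delta$.

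\subsection*{Stage 1: Reduction to one degree of freedom}

\begin{majthm}\label{red}
Let $I_0\in D$ and $|E-h(I_0)|\le C\e$. There are $r_1=Q^{-*}$ and symplectic coordinates $(x,y,t,p)$, with $x,t\in\T$, in which a part of $\{H=E\}$ is the graph $p=-K(x,y)-R(x,y,t)$ over $|y|<r_1$. Moreover:
\begin{enumerate}
\item[(i)] The \emph{cell} $\{|y|\le r_1/10\}$ contains all points of the level with $|I-I_0|\le Q^{-*}$. On it the Liouville measure is at most $CQ\,dx\,dy\,dt$.
\item[(ii)] $K=P(y)+U(x,y)$, where $P$ and $K$ are holomorphic and bounded by $1$ for $|y|<r_1$, $|\Im x|<s/4$. The remainder $R$ is holomorphic and bounded by $e^{-cQ}$ for $|y|<r_1$ and $|\Im x|,|\Im t|<Q^{-2}$.
\item[(iii)] $\max_{2\le j\le m}|P^{(j)}(y)|\ge Q^{-*}$ for real $|y|\le r_1/2$.
\item[(iv)] $U=v\,(V(x)+o(1))$ uniformly, with $0\le v\le\e Q^*$. Along any sequence of cells with $\e\to0$ and $v>0$, a subsequence of the functions $V$ converges uniformly on $|\Im x|<s/4$. The limit is non-constant and has at most $\nu(f)$ critical points on each level, counted with multiplicity.
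\end{enumerate}
\end{majthm}

In the cell, the orbits of $H$ are those of the Hamiltonian $K+R$ with time $t$.

\subsection*{Stage 2: Regular orbits and action-angle variables}
Let $\kappa\ge2$ be the number given by Proposition~\ref{model} for $N=(m-1)\nu(f)$. Put
\[
\ell=Q^{1/(\kappa+4)},\qquad\rho=e^{-\ell}.
\]
Note that $\rho$ is smaller than any fixed power of $1/Q$. An orbit $\gamma$ of $K$ through the cell is \emph{regular} if $|\nabla K|\ge\rho$ along it. Such an orbit is closed. We write $T(w)$ for the period of the neighboring orbit of energy $K(\gamma)+w$.

\begin{majthm}\label{aa}
The points $(x,y)$ of the cell whose orbit is not regular have area at most $Q^*\rho^{1/(2m)}$.

There is an absolute $A\ge1$ such that every regular orbit $\gamma$ has real holomorphic action-angle coordinates $(\theta,J)$ on $|\Im\theta|,|J|<\rho^A$, with the following properties. Their image lies within distance $\rho$ of $\gamma=\{J=0\}$. In them $K=\cK(J)$ and $\rho^A\le|\cK'|\le\rho^{-A}$. The real annulus $|J|\le\rho^A/4$ contains the $\rho^{3A}$-neighborhood of $\gamma$, and the neighboring orbits with $|w|\le\rho^{3A}$.
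\end{majthm}

\subsection*{Stage 3: The period is not flat}
This is the main step.

\begin{majthm}\label{flat}
For every cell and every regular orbit,
\[
\osc_{|w|\le\rho^{3A}}T(w)\ge\exp(-\ell^{\kappa+1}),
\]
where the oscillation is taken over real $w$.
\end{majthm}

\subsection*{Stage 4: Applying KAM}

\begin{proof}[Proof of Theorem~\ref{D} from Theorems~\ref{red}--\ref{flat}]
Fix a regular orbit and its action-angle coordinates. Since $T=2\pi/|\cK'|$, Theorem~\ref{flat} gives
\[
\sup_{|J|\le\rho^A/4}|\cK''|\ge\rho^{2A}\exp(-\ell^{\kappa+1}).
\]
Also $|\cK''|\le2\rho^{-2A}$ on the complex disc $|J|<\rho^A/2$. Put $\eta=\exp(-\ell^{\kappa+3})$, and let $Z$ be the set of real $|J|\le\rho^A/4$ with $|\cK''(J)|\le\eta$. If $\meas Z\ge\rho^{7A}$, then (T1) bounds the supremum above by $\exp(-c\ell^{\kappa+2})$, a contradiction. Hence $\meas Z<\rho^{7A}$.

We apply (T3), with $c\eta$ in place of $\eta$, to the autonomous Hamiltonian $\exp(\cK(J)+p+R)$ on
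\[
B=\big([-\rho^A/4,\rho^A/4]\setminus Z\big)\times[-1,1].
\]
The Hessian determinant of $e^{\cK+p}$ is $e^{2(\cK+p)}\cK''$. The perturbation is $O(e^{-cQ})$, which is smaller than any power of $\eta$ because $Q=\ell^{\kappa+4}$. So KAM tori cover $B\times\T^2$ up to measure $e^{-cQ}$, with a new $c$.

Each of these tori projects along $p$ to an invariant torus of $K+R$. The projection is a KAM torus of $H$, since an analytic time change of a Diophantine linear flow is analytically linearizable. A point $(\theta,J,t)$ on no such projection gives a whole uncovered segment $|p|\le1$. Thus the non-torus part of $\{|J|\le\rho^A/4\}$ has measure at most $C\rho^{7A}$.

The regular orbits of a cell are covered by $C\rho^{-6A}$ such annuli. The set $\{H=E\}\cap(D\times\T^2)$ is covered by $Q^*$ cells. The non-torus set of the level therefore has measure at most
\[
Q^*\big(\rho^{1/(2m)}+\rho^A\big)\le e^{-c\ell}.
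\]
Any $a<b/(\kappa+4)$ will do.
\end{proof}

\section{Reduction to one degree of freedom}

We prove Theorem~\ref{red}. Put $\alpha=Q^{-\beta-2}$ and $r_0=\alpha/Q^2$.

Call $I_0$ \emph{resonant} if $|\omega(I_0)\cdot k|<\alpha$ for some primitive $k$ with $|k|\le Q$. In this case let $\Lambda=\Z k$, and otherwise let $\Lambda=\{0\}$. In the resonant case we use the identity
\[
(\omega\cdot l)k-(\omega\cdot k)l=\pm\det(k,l)\,\omega^\perp .
\]
Together with \eqref{ca} it gives
\begin{equation}\label{div}
|\omega(I_0)\cdot l|\ge c/Q\qquad\text{for }l\notin\Z k,\ |l|\le Q.
\end{equation}
So in both cases $|\omega(I)\cdot l|\ge\alpha/2$ for $l\notin\Lambda$, $|l|\le Q$ and complex $|I-I_0|<r_0$.

\subsection{Averaging}
We use the norms $\|F\|_{\varrho,\sigma}=\sum_le^{\sigma|l|}\sup_{|I-I_0|<\varrho}|F_l|$. Then $\|\e f\|_{r_0,s-1/Q}\le\e':=C\e Q^2$.

Write $H=h+G+F$, where $F$ collects the harmonics $l\notin\Lambda$ with $|l|\le Q$. Solve $\{h,\chi\}=-F$, so that $\|\chi\|\le2\|F\|/\alpha$. If $\phi^t$ is the flow of $\chi$, then
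\[
H\circ\phi^1=h+G+F^+,\qquad F^+=\int_0^1\{G+tF,\chi\}\circ\phi^t\,dt .
\]
Reduce both widths by $r_0/(4Q)$. The Cauchy estimates for brackets and Lie series (as in \cite{P93}) give $\|F^+\|\le Q^*\e'\|F\|$, as long as $\|G\|+\|F\|\le2\e'$. Split $F^+$ in the same way and repeat, $\lfloor Q\rfloor$ times in all.

At each step $\|F\|$ is at least halved, and the total change of $G$ is at most $\e^2Q^*$. The composed transformation $\Psi$ is $\e Q^*$-close to the identity. Let $g$ and $f_\Lambda$ be the parts of the final $G$ and of $f$ with harmonics in $\Lambda$. The other harmonics of $G$ have $|l|>Q$. We obtain
\begin{equation}\label{nf}
H\circ\Psi=h+g+\widetilde R,\qquad\|g-\e f_\Lambda\|_{r_0/2,\,s-2/Q}\le\e^2Q^*,\qquad\|\widetilde R\|_{r_0/2,\,s/2}\le e^{-cQ}.
\end{equation}

\subsection{Solving for the energy level}
In the resonant case, complete $k$ to a basis $(k,k')$ of $\Z^2$ with $|k'|\le|k|$. Otherwise let $(k,k')$ be the standard basis, ordered so that $|\omega(I_0)\cdot k'|\ge c$. By \eqref{div}, the number $\Omega=\omega(I_0)\cdot k'$ satisfies $c/Q\le|\Omega|\le CQ$. Set
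\[
x=k\cdot\ph,\qquad t=k'\cdot\ph,\qquad I=I_0+yk+pk' .
\]
Write $g=g_0(I)+g_1(I,x)$, where $g_1$ has zero mean in $x$.

Let $r_1=r_0/Q^8$. For $|y|<r_1$ and $|p|<r_0/Q^4$, the $p$-derivative of each of the functions
\[
h+g_0,\qquad h+g,\qquad h+g+\widetilde R
\]
is $\Omega(1+o(1))$. At $p=0$ they differ from $E$ by $O(Qr_1)$, which is $o(|\Omega|r_0/Q^4)$. So each of them equals $E$ on a unique holomorphic graph. We call these graphs $p=-P$, $p=-K$ and $p=-K-R$. This gives (i) and (ii), and also
\begin{equation}\label{U}
U=K-P=(1+o(1))\,g_1/\Omega,
\end{equation}
where $g_1$ is evaluated on the second graph.

For (iii), note that $h+g_0$ is constant on the curve $I_0+yk-P(y)k'$. The tangent vector $k-P'k'$ has length between $1/Q$ and $Q^*$. Suppose $|P^{(j)}(y)|\le\delta$ for $2\le j\le m$. Then the first $m$ derivatives of $h+g_0$ in the tangent direction are at most $\delta Q^*$. Condition \eqref{cb} holds uniformly near $D$, and these derivatives of $g_0$ are at most $\e Q^*$. So $\delta\ge Q^{-*}$.

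\subsection{The potential}
In the non-resonant case $U=0$, and we take $v=0$. In the resonant case let $M=\max_{x\in\T}|f^k(I_0,x)|$. We claim that
\begin{equation}\label{Mlow}
M\ge c|k|^{-\beta}e^{-s|k|}.
\end{equation}
For large $|k|$, condition \eqref{cd} gives this bound for $|f_k(I_0)|$, because $\alpha=o(|k|^{-\beta})$. For the finitely many other $k$ it follows from \eqref{cc} and compactness, because $\alpha\to0$.

By \eqref{nf} and $|k|\le Q$, for $|\Im x|<s/4$ we have
\[
|g_1(I,x)-\e f^k(I_0,x)|\le C\big(\e^2Q^*+\e r_0\big)e^{-s|k|}=o(\e M).
\]
Put $v=\e M/|\Omega|$ and $V=\operatorname{sign}(\Omega)f^k(I_0,\cdot)/M$.

Along a subsequence, either $|k|\to\infty$ or $k$ is constant. In the first case \eqref{Mlow} shows that the first harmonic dominates, so a further subsequence of $V$ tends to some $\cos(x+x_0)$. In the second case we may assume $I_0\to I_\infty\in R_k$, and $V$ tends to a non-zero multiple of $f^k(I_\infty,\cdot)$. With \eqref{U} this proves (iv). \qed

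\section{Regular orbits}

We prove Theorem~\ref{aa}. Along an orbit of $K$, the function $P$ varies by at most $\e Q^*$. By (iii) and (T2), $y$ varies by at most $\e^{1/m}Q^*$. So orbits through the cell stay in $|y|\le r_1/5$, where $\|K\|_{C^{4m}}\le Q^*$.

We use Yomdin's quantitative Sard theorem \cite{Yo}. For a function on the unit square with $C^q$ norm at most $M\ge1$, the values at points where the gradient is smaller than $\rho$ are covered by $C(M/\rho)^{2/q}$ intervals of length $\rho$. With $q=4m$ and after rescaling, the energies of non-regular orbits lie in $Q^*\rho^{-1/(2m)}$ such intervals. By (iii) and (T2) in the variable $y$, the preimage of each interval has area at most $Q^*\rho^{1/m}$. This proves the first assertion.

Let $\gamma$ be regular, of energy $e_0$. Within complex distance $\rho$ of $\gamma$, the first two derivatives of $K$ are at most $1/\rho$. So each point of $\gamma$ is the center of a holomorphic flow box with coordinates $(e,\tau)$, energy and time, where $|e-e_0|,|\tau|<\rho^5$. The box contains a ball of radius $\rho^7$, and $\gamma$ crosses it once. Covering $\gamma$ by such balls gives $\rho^5\le T(0)\le\rho^{-10}$.

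Take boxes along $\gamma$ at equal time steps of size at most $\rho^9$. At most $\rho^{-20}$ are needed. The transition maps are $(e,\tau)\mapsto(e,\tau-\sigma_j(e))$, with $\sigma_j$ holomorphic and bounded by $\rho^5$ for $|e-e_0|<\rho^9$. By the Cauchy estimate, all partial sums of the $\sigma_j$ vary by less than $\rho^{10}$ for $|e-e_0|<\rho^{35}$.

Hence the boxes glue to a holomorphic map of $(e,\tau)$, defined for these $e$ and for $\tau$ within $\rho^9$ of $[0,T(0)]$. It has period $T=\sum\sigma_j(e)$ in $\tau$. Now set $\theta=2\pi\tau/T$ and $dJ=T\,de/2\pi$. All the bounds are absolute powers of $\rho$, so the remaining assertions hold for a large absolute $A$. \qed

\section{The period is not flat}

\subsection{The rescaled resonance}
We first treat limits with separated variables. There is no restriction on their singularities.

\begin{prop}\label{model}
For each $N\ge1$ there is $\kappa\ge2$ with the following property. Let $K_n$ be real holomorphic functions, $2\pi$-periodic in $x$, converging locally uniformly on $\{|\Im x|<\sigma\}\times\C$ to
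\[
K_\infty=P_\infty(y)+V_\infty(x).
\]
Here $P_\infty$ is a polynomial of degree at least $2$ and $V_\infty$ is non-constant. Assume that on each level the real critical points of $K_\infty$ have total Milnor number at most $N$.

Let $\gamma_n$ be closed orbits of $K_n$ through a bounded sequence of points, with $|\nabla K_n|\ge\rho_n=e^{-\ell_n}$ on $\gamma_n$, where $\ell_n\to\infty$. Then, for every fixed $A'\ge3$ and all large $n$, the period functions satisfy
\[
\osc_{|w|\le\rho_n^{A'}}T_n(w)\ge\exp(-\ell_n^\kappa).
\]
\end{prop}

\begin{proof}
Suppose the inequality fails along a subsequence. The $\gamma_n$ stay in a compact set, since $|P_\infty|\to\infty$. We may assume that $e_n=K_n(\gamma_n)$ converges to some $e$. We write $\rho,\ell$ for $\rho_n,\ell_n$. In this proof $c$ and $C$ may depend on the sequence and on $A'$, but not on $n$.

\smallskip\noindent\emph{Step 1: polynomial charts.}
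Take a real critical point of $K_\infty$ on the level $e$. After changing $x$ and $y$ separately, we have near it
\[
K_\infty-e=F:=\pm x^{\mu_1+1}\pm y^{\mu_2+1}.
\]
We claim that there are real holomorphic maps $\psi_n\to\mathrm{id}$ on a fixed bidisc such that $F_n=K_n\circ\psi_n-e_n$ are polynomials of bounded degree converging to $F$.

Work with real power series, with the norm $\sum|c_{ij}|\delta^{i+j}$ for a small fixed $\delta$. Let $S$ range over the span of the monomials $x^iy^j$ with $i<2\mu_1$ and $j<2\mu_2$. The operator
\[
(q_1,q_2,S)\mapsto q_1F_x^2+q_2F_y^2+S
\]
has a bounded right inverse, because $F_x$ and $F_y$ are monomials. The same holds, uniformly for large $n$, with $K_n$ in place of $F$. So
\[
K_n-e_n-F=q_1(\partial_xK_n)^2+q_2(\partial_yK_n)^2+S_n,\qquad q_1,q_2,S_n\to0 .
\]
We look for $\psi_n(z)=z+W(z)\nabla K_n(z)$, with $W$ a $2\times2$ matrix. Taylor's formula gives
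\[
K_n\circ\psi_n=K_n+\nabla K_n^\top\big(W+W^\top LW\big)\nabla K_n,\qquad
L=\int_0^1(1-t)\Hess K_n(z+tW\nabla K_n)\,dt .
\]
The equation $W+W^\top LW=-\operatorname{diag}(q_1,q_2)$ has a small holomorphic solution, by the implicit function theorem. Then $F_n=F+S_n$, which proves the claim.

In each chart fix a small closed ball $\mathbb B\subset\C^2$ around the origin whose boundary is transverse to $\{F=0\}$ \cite{Mi}. For large $n$, the polynomial $F_n$ has $\mu_1\mu_2$ critical points in $\mathbb B$, counted with multiplicity. Let $\Sigma$ be the set of their critical values, over all charts. It has at most $N$ elements, and they tend to $0$.

Put $\delta_n=\rho^{A'}/(4N)$. Some real $w_0$ with $|w_0|\le\rho^{A'}/2$ is at distance at least $\delta_n$ from $\Sigma$. We replace $\gamma_n$ by the neighboring orbit of energy $e_n+w_0$, and shift the energy accordingly. From now on
\begin{equation}\label{hyp}
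\dist(0,\Sigma)\ge\delta_n,\qquad|T_n(w)-T_n(0)|\le\exp(-\ell^\kappa)\quad\text{for }w\in[-\delta_n,\delta_n].
\end{equation}

\smallskip\noindent\emph{Step 2: analytic continuation.}
On each real half-branch of $\{F=0\}$ choose a point inside $\mathbb B$, and a real line transverse to the branch there. Let $\Pi$ be a polynomial of the same bounded degree close to $F$. For $|w|\le\tau$, with $\tau$ small and fixed, the fiber
\[
X_{\Pi,w}=\{\Pi=w\}\cap\mathbb B
\]
is transverse to $\partial\mathbb B$. It meets the complexification of each line, near the chosen point, in one point that depends holomorphically on $w$. Let $Z_{\Pi,w}$ be the set of these marked points. Away from the critical values, the pairs $(X_{\Pi,w},Z_{\Pi,w})$ form a locally trivial fibration over $w$.

Cut $\gamma_n$ at the marked points that it passes. This gives a bounded number of arcs, or leaves one closed curve. Each piece either lies in one of the balls, or stays a fixed distance from the critical points of $K_\infty$.

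For a piece of the second kind, the transit time is holomorphic and bounded for $|w|\le\tau$, after reducing $\tau$. For a piece of the first kind, the transit time is the integral of
\[
j_n\,\frac{dx\wedge dy}{dF_n}
\]
over a class in $H_1(X,Z;\Z)$. Here $j_n$ is the Jacobian of the chart, which is holomorphic and bounded. Hence $T_n$ continues analytically along every path in $\{|w|\le\tau\}\setminus\Sigma$.

\smallskip\noindent\emph{Step 3: a bound on the continuation.}
We claim that after continuation from $0$ to $w$ along a polygonal path with $j$ sides,
\begin{equation}\label{bound}
|T_n(w)|\le C^{j+1}\dist(w,\Sigma)^{-C}.
\end{equation}

The fibers $X_{\Pi,w}$ form a semialgebraic family. Hardt's theorem \cite[Theorem 9.3.2]{BCR} splits the parameter set of such a family into finitely many semialgebraic pieces. Over each piece the family is semialgebraically trivial, compatibly with any finite list of semialgebraic subfamilies. We use it to triangulate all the fibers, semialgebraically in $(\Pi,w)$ and compatibly with their real parts and marked points. The edges are bounded in number. They are semialgebraic arcs of bounded degree in $\mathbb B$, so they have bounded length.

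Define the \emph{size} of a class in $H_1(X,Z;\Z)$ as the least sum of the absolute values of the coefficients of a simplicial representative. The pieces of $\gamma_n$ have bounded size.

Now apply Hardt's theorem to the sets
\[
\{(z,t):0\le t\le1,\ z\in X_{\Pi,(1-t)w_1+tw_2}\},
\]
with parameters $(\Pi,w_1,w_2)$. As subfamilies take the marked points and the simplices of the two end fibers. There are finitely many topological types. Suppose the segment $[w_1,w_2]$ avoids the critical values. Then the inclusions of both end fibers are homotopy equivalences of pairs, and they define the transport of homology classes. Only finitely many transport maps occur. So transport along any such segment multiplies size by at most a constant $C$.

After $j$ sides, each class is therefore represented by a chain of length at most $C^{j+1}$. On this chain the form is bounded by $C/|\nabla F_n|$. Let $c_i(\Pi)$ be the critical values of $\Pi$ in $\mathbb B$, with multiplicity. The continuous semialgebraic function $\prod_i|\Pi(z)-c_i(\Pi)|$ vanishes wherever $\nabla\Pi(z)=0$. The \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} gives $|\nabla F_n|\ge c\,\dist(w,\Sigma)^C$ on the fiber. This proves \eqref{bound}.

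\smallskip\noindent\emph{Step 4: a flat period is bounded.}
We carry the estimate \eqref{hyp} out to $|w|=\tau/4$. A chain of discs in the $w$-plane would have length of order $\ell$, which loses too much. We work with $\zeta=\log w$ instead.

The set $\log\Sigma$ lies on at most $N$ vertical lines, and on at most $N$ horizontal lines modulo $2\pi i$. Choose $\vartheta$ such that the line $\Im\zeta=\vartheta$ is at distance at least $\pi/N$ from $\log\Sigma$. Put $u_0=\log(\delta_n/4)$ and $u_1=\log(\tau/4)$. Let $S$ consist of $u_0$, $u_1$ and the numbers $\log|\varsigma|$ with $\varsigma\in\Sigma$. For $u\in[u_0,u_1]$ let $\Delta_u$ be the disc with center $u+i\vartheta$ and radius
\[
\varrho(u)=\tfrac12\max\{1/N,\ \dist(u,S)\}.
\]

Each $\Delta_u$ stays at distance $c$ from $\log\Sigma$, and $c\delta_n\le|w|\le\tau$ on it. Its points are reached along the line and then inside the disc, by paths of length at most $C\ell$. These correspond to polygonal paths in $w$ with at most $C\ell$ sides. So \eqref{bound} gives $|T_n|\le e^{C\ell}$ on every $\Delta_u$, and also on $|w|<\delta_n/2$.

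By \eqref{hyp} and (T1), we have $|T_n-T_n(0)|\le e^{C\ell}\exp(-c\ell^\kappa)$ on the disc concentric with $\Delta_{u_0}$ of one quarter its radius. Move from $u_0$ to $u_1$ in steps $\varrho(u)/10$. At each step, the three circles theorem transfers such a bound to the next quarter disc, with the factor $\exp(-c\ell^\kappa)$ replaced by its square root. The number of steps is at most
\[
C_0\int_{u_0}^{u_1}\frac{du}{\varrho(u)}+1\le C_0'(N+1)\log\ell+C,
\]
with $C_0$ and $C_0'$ absolute. At $w_1=\tau e^{i\vartheta}/4$ we obtain
\[
|T_n(w_1)-T_n(0)|\le e^{C\ell}\exp\big(-c\,\ell^{\kappa-C_0'(N+1)}\big).
\]
We set $\kappa=C_0'(N+1)+2$. Then the right side tends to $0$.

Here $T_n(w_1)$ is the continuation along the single segment $[0,w_1]$, and $\dist(w_1,\Sigma)\ge\tau/8$. By \eqref{bound} with $j=1$, the numbers $T_n(w_1)$ are bounded. Hence $T_n(0)$ is bounded.

\smallskip\noindent\emph{Step 5: a bounded period is not flat.}
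The vector fields of $K_n$ are uniformly bounded and Lipschitz on compact sets, so the periods are bounded below. Along a subsequence, $T_n(0)\to T_*>0$, the orbits $\gamma_n$ have a common winding number $\iota\in\{0,\pm1\}$, and points $z_n\in\gamma_n$ converge to some $z_\infty$.

Lift the flows $\phi_n^t$ to the plane, and put
\[
G_n(z)=\phi_n^{T_n(0)}(z)-z-(2\pi\iota,0).
\]
On a fixed complex ball around $z_\infty$, these maps are holomorphic and converge to the corresponding map $G_\infty$ for $K_\infty$ and $T_*$.

A real point within $c\delta_n$ of $z_n$ lies on a neighboring orbit with $|w|\le\delta_n$. By \eqref{hyp}, $|G_n|\le C\exp(-\ell^\kappa)$ at such points. Applying (T1) on each real line through $z_n$ gives $|G_n|\le C\exp(-c\ell^{\kappa-1})$ on a fixed real ball. So $G_\infty$ vanishes on an open set.

The flow of $K_\infty$ is complete and analytic. Therefore $G_\infty$ vanishes on all of $\R^2$. But $\dot x=P_\infty'(y)$ and $\deg P_\infty\ge2$. For orbits starting at large $y$, the displacement in $x$ during the time $T_*$ is arbitrarily large. This is a contradiction.
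\end{proof}

\subsection{Proof of Theorem~\ref{flat}}
Suppose the theorem fails for a sequence of regular orbits $\gamma$ with $\e\to0$. Take a point $(x_0,y_0)\in\gamma$. Passing to a subsequence, either $v=0$ throughout or $v>0$ throughout.

If $v>0$, define the width $\varrho$ of the resonance by
\[
\max_{1\le j\le m}|P^{(j)}(y_0)|\,\varrho^j/j!=v .
\]
By (ii) and (iii) of Theorem~\ref{red},
\[
Q^{-*}\varrho^m\le v\le Q^*\varrho,\qquad\varrho\le\e^{1/m}Q^* .
\]
Consider
\[
\widetilde K(x,y)=\big(K(x,y_0+\varrho y)-P(y_0)\big)/v .
\]
The Taylor terms of $P$ of order above $m$ contribute $O(Q^*\varrho)$ on bounded sets. By (iv), a subsequence of $\widetilde K$ converges locally uniformly to $P_\infty(y)+V_\infty(x)$, with $1\le\deg P_\infty\le m$.

\smallskip\noindent\emph{Case 1: $v>0$ and $\deg P_\infty\ge2$.}
The critical points of $P_\infty$ have total multiplicity at most $m-1$. So the total Milnor number on any level is at most $(m-1)\nu(f)$.

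On the rescaled orbit, $|\nabla\widetilde K|\ge Q^{-*}\rho\ge\rho^2$. Energies and periods are related by $w=v\widetilde w$ and $T=(\varrho/v)\widetilde T$, where $v\le1$ and $\varrho/v\ge\rho$. We apply Proposition~\ref{model} with $\rho_n=\rho^2$ and $A'=3A$. It shows that the oscillation of $T$ is at least $\rho\exp(-(2\ell)^\kappa)$. This exceeds $\exp(-\ell^{\kappa+1})$, a contradiction.

\smallskip\noindent\emph{Case 2: $v=0$, or $P_\infty$ is linear.}
Here the orbit is a graph, and its twist comes from $P$. Put $d=|P'(y_0)|>0$ and
\[
M(\lambda)=\sum_{j\ge2}|P^{(j)}(y_0)|\,\lambda^{j-1}/(j-1)! .
\]
By (ii) and (iii) there is $r_2=Q^{-*}\le r_1/10$ such that, for $\lambda\le r_2$, the terms with $j\le m$ make up at least half of this sum. Fix the largest $\lambda\le r_2$ with $M(\lambda)\le d/10$. We claim that
\begin{equation}\label{vsmall}
v/\lambda=o(M(\lambda)),\qquad M(\lambda)/d^2\ge Q^{-*}.
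\end{equation}
If $\lambda=r_2$, then $M(\lambda)\ge Q^{-*}$, and both statements follow. Otherwise $M(\lambda)=d/10$, which gives the second statement. For the first we may assume $v>0$. Since $P_\infty$ is linear, $v\sim d\varrho$, and $M(L\varrho)=o(d)$ for every fixed $L$. So $\varrho/\lambda\to0$ and $v/\lambda=o(d)$.

On the disc $|y-y_0|<\lambda$ we have $|P'-P'(y_0)|\le d/10$ and $|U|\le Cv=o(d\lambda)$. For real $x$ and complex $|w|\le d\lambda/4$, the equation $K=K(\gamma)+w$ therefore has a unique solution $y=Y(x,w)$ in this disc. It lies within $Cv/d$ of the solution $Y_0(w)$ of $P(Y_0)=P(y_0)+w$. By the Cauchy estimate, for $|w|\le d\lambda/5$,
\[
\pm T(w)=\int_0^{2\pi}\partial_wY\,dx=\frac{2\pi}{P'(Y_0(w))}+O\Big(\frac v{d^2\lambda}\Big).
\]

The image of $\{|w|\le d\lambda/8\}$ under $Y_0$ contains the disc $|y-y_0|\le\lambda/10$. On that disc $P'$ oscillates by at least $cM(\lambda)$. By \eqref{vsmall}, the oscillation of $T$ on the complex disc $|w|\le d\lambda/8$ is at least $Q^{-*}$.

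At an extremum of $Y(\cdot,0)$ we have $K_x=0$, so $\rho\le|K_y|\le2d$. Hence $|T|\le C/\rho$ for $|w|\le d\lambda/5$. Now (T1) shows that the oscillation of $T$ on the real interval $|w|\le\rho^{3A}$ is at least $\exp(-C\ell^2)$. As $\kappa\ge2$, this is again a contradiction. \qed

\section{Genericity of the perturbation}

We prove Proposition~\ref{genf}. Let $f^\xi=f+\sum\xi_le^{-s|l|}e^{il\cdot\ph}$, and fix a primitive $k$.

\smallskip\noindent\emph{The first harmonic.}
For $\delta>0$, call $\xi_k$ \emph{$\delta$-bad} if there is $I\in D$ with
\[
|\omega(I)\cdot k|\le\delta|k|\quad\text{and}\quad|e^{s|k|}f_k(I)+\xi_k|\le\delta .
\]
Apply \eqref{cb} and (T2) along lines parallel to $k$. The $\delta$-neighborhood of the set defined by the first inequality has area at most $C\delta^{1/(m-1)}$. So that set is covered by $C\delta^{1/(m-1)-2}$ discs of radius $\delta$. The functions $e^{s|k|}f_k$ are uniformly Lipschitz near $D$. Hence the $\delta$-bad values have area at most $C\delta^{1/(m-1)}$, uniformly in $k$.

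\smallskip\noindent\emph{Multiplicities.}
Suppose that, for some $I\in D$, the function $(f^\xi)^k(I,\cdot)$ is constant or has at least four critical points on one level, counted with multiplicity. Then there are distinct points $x_1,\dots,x_q$ and integers $\mu_i\ge1$ with $\sum\mu_i=4$ such that the values at the $x_i$ coincide and the derivatives of orders $1,\dots,\mu_i$ vanish at $x_i$.

These are $q+3$ affine equations for $(\xi_k,\xi_{2k},\xi_{3k},\xi_{4k})\in\R^8$. They are independent, by Hermite interpolation with trigonometric polynomials of degree $4$. They depend on only $q+2$ parameters, namely $I$ and the $x_i$. So, whatever the other coefficients are, this happens only for a null set of $(\xi_k,\dots,\xi_{4k})$.

\smallskip\noindent\emph{Conclusion.}
For (2), take $\delta=|k|^{-3m}$. The probabilities that $\xi_k$ is $\delta$-bad are summable over $k\in\Z^2$, and the Borel--Cantelli lemma gives \eqref{cd}. The count of multiplicities gives \eqref{cc} and $\nu\le3$ almost surely.

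For density in (1), fix $\tau>0$ and take $\delta$ with $C\delta^{1/(m-1)}<\tau^2$. For every pair $\pm k$, choose the four coefficients of modulus at most $\tau$, outside the null set, and with $\xi_k$ not $\delta$-bad.

For openness, condition \eqref{cd} with $\beta=0$ holds uniformly near a given $f$ that satisfies it. So there is $k_0$, uniform near $f$, such that for $|k|\ge k_0$ and $I\in R_k$ the potential $f^k(I,\cdot)$ has exactly two critical points, both simple. For each of the finitely many other $k$, condition \eqref{cc} and the bound $3$ on multiplicities are open, by compactness of $R_k$ and Hurwitz's theorem.

The perturbations used do not depend on $I$, which gives the last assertion. \qed

\end{document}
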